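\documentclass[12pt,a4paper,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\II}{\mathrm{II}}
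\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{The vanishing dissipation limit for steady supersonic flows with shocks in two space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study stationary solutions in two space dimensions of hyperbolically regularized systems of conservation laws and of the barotropic Navier--Stokes equations, near a supersonic state. For inflow data of small total variation we prove that the solution exists on the whole downstream half plane. Its total variation and its $L^1$-Lipschitz dependence on the data are bounded independently of the dissipation parameter. As this parameter tends to zero, the solutions converge to the entropy solution of the inviscid system. The limit need only have bounded variation, and may contain infinitely many interacting shocks, rarefaction waves and slip lines. The proof decomposes the gradient into travelling waves whose slope is an operator built from the shift on $\ell^2$.
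\end{abstract}

\section{Introduction}

Fix $n\in\NN$, a ball $\mathcal V\subset\RR^n$ with centre $v^\ast$, and the half plane $\Omega=(0,\infty)\times\RR$. For $\eps>0$ we study the stationary inflow problem
\begin{equation}\label{sys}
g(v)_x+f(v)_y=\eps B^{kl}\partial_k\partial_l v\quad\text{in }\Omega,\qquad v(0,y)=v_0(y).
\end{equation}
Both $x$ and $y$ are space variables, $\partial_1=\partial_x$, $\partial_2=\partial_y$, and repeated indices $k,l$ are summed over $1,2$. The fluxes $f,g:\mathcal V\to\RR^n$ are smooth, and the $B^{kl}=(B^{lk})^t$ are constant real matrices. We assume:
\begin{itemize}
\item[A1] $Df(v)$ and $Dg(v)$ are symmetric for all $v$, and $Dg(v^\ast)$ is positive definite;
\item[A2] the eigenvalues $\lambda_1<\dots<\lambda_n$ of $Df(v^\ast)$ relative to $Dg(v^\ast)$ are simple;
\item[A3] either (E): $\xi_k\cdot B^{kl}\xi_l>0$ for all $(\xi_1,\xi_2)\in\RR^{2n}\setminus\{0\}$, or (NS): \eqref{sys} is the Navier--Stokes system \eqref{NS} below;
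\item[A4] each characteristic field is genuinely nonlinear or linearly degenerate.
\end{itemize}
The two cases in A3 have the following origins.
\begin{itemize}
\item[(a)] The two-dimensional version of the hyperbolically regularized systems of B\"arlin \cite{B24}, which model causal dissipation \cite{FT14}, is
\[
f^0(v)_t+g(v)_x+f(v)_y=\eps B(\Delta v-v_{tt}),\qquad B=B^t>0 .
\]
Its time-independent solutions satisfy \eqref{sys} with $B^{kl}=\delta_{kl}B$, an instance of (E). Patterns translating with a velocity $s$, $|s|<1$, lead to $B^{kl}=(\delta_{kl}-s_ks_l)B$, which also satisfies (E).
\item[(b)] Steady barotropic gas flow with constant viscosities $\eta>0$, $\zeta\ge0$ and sound speed $c=\sqrt{p'(\rho)}>0$ is governed by
\begin{equation}\label{NS}
\dv(\rho u)=0,\qquad \dv(\rho u\otimes u)+\nabla p(\rho)=\eps(\eta\Delta u+\zeta\nabla\dv u).
\end{equation}
\end{itemize}

We comment on the assumptions. A1 is Godunov's symmetric structure \cite{G61}, together with the requirement that $v^\ast$ be supersonic in the $x$-direction. With A2 it makes
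\begin{equation}\label{inv}
g(v)_x+f(v)_y=0
\end{equation}
strictly hyperbolic, with $x$ as the evolution variable. A4 is used only to identify the limit $\eps\to0$.

For \eqref{NS} take $v=(\int^\rho c^2\rho^{-1}d\rho-|u|^2/2,\,u)$. Then $g=\nabla_v(pu_1)$, $f=\nabla_v(pu_2)$, and for a variation $(\dot\rho,\dot u)$
\[
\dot v\cdot Dg\,\dot v=u_1\big(c^2\dot\rho^2/\rho+\rho|\dot u|^2\big)+2c^2\dot\rho\,\dot u_1 .
\]
So A1 says that $u_1^\ast>c^\ast$. With $\nu=(-\sigma,1)$, the characteristic slopes $\sigma$ are the three distinct roots of $u\cdot\nu=0$ and $(u\cdot\nu)^2=c^2(1+\sigma^2)$, so A2 holds. The streamline field is linearly degenerate. The two acoustic fields are genuinely nonlinear if $(\rho c)'\ne0$, as for $p=\rho^\Gamma$ with $\Gamma\ge1$.

From now on $v^\ast=0$. We choose eigenvectors $r_i$ with $r_i\cdot Dg(0)r_j=\delta_{ij}$ and put
\[
\nu=(-\sigma,1),\qquad B_\nu=\nu_k\nu_lB^{kl},\qquad \mu_i=r_i\cdot B_\nu r_i\big|_{\sigma=\lambda_i}.
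\]
In case (NS) we split vectors as $v=(v^\I,v^\II)\in\RR\times\RR^2$. In case (E) we put $v^\II=v$, and $v^\I$ is absent. In both cases the $B^{kl}$ only involve the block $\II$, and $\xi_k\cdot B^{kl}\xi_l$ is positive definite on that block. Moreover $\mu_i>0$; for (NS) this is because $r_i^\II\neq0$, see \eqref{table}.

Whether a dissipation mechanism selects the admissible solutions of a conservation law is a question going back to Gelfand \cite{G59}. The theory of shock profiles answers it one wave at a time. Weak profiles exist \cite{MP85} and are spectrally stable in one dimension, for parabolic \cite{FS02} and for hyperbolic regularizations \cite{B24}. Sroczinski and Zumbrun \cite{SZ25} derive nonlinear from spectral stability for hyperbolic regularizations in several dimensions, and name the limit of small dissipation as an open direction.

General solutions of small variation have been reached in one space dimension. Bianchini and Bressan \cite{BB05} proved uniform BV bounds, stability and convergence for the identity viscosity matrix. Bianchini \cite{B06} treated the Jin--Xin model, and Haspot and Jana \cite{HJ25} obtained BV bounds for viscosity matrices commuting with the flux Jacobian. Chen, Kang and Vasseur \cite{CKV24} obtained small BV solutions as limits of barotropic Navier--Stokes flows by relative entropy.

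In several dimensions, the limit theorems with shocks that we know of concern a single front, curved \cite{GMWZ05,GMWZ06} or planar \cite{CCVW26}, or potential flow with specially designed artificial viscosity \cite{M85,CSW08}. The inviscid system \eqref{inv}, in contrast, has a complete theory for small BV data \cite{Gl65,Br00}, which has long been applied to supersonic flow (see e.g.\ \cite{CZZ06}). We show that this whole class of two-dimensional flows arises as the limit of \eqref{sys}.

Two features separate \eqref{sys} from the setting of \cite{BB05}. It is a boundary value problem, elliptic or of mixed type, in which information also travels upstream. And the dissipation couples the characteristic families at linear order, so there are no scalar equations with a maximum principle. We keep the plan of \cite{BB05}: write the gradient as a sum of travelling waves, and control the errors by functionals of length, area and transversal interaction. What is new is that the slope of the $i$-th wave is not a function of $(x,y)$ but the constant operator $\lambda_i+KS$, where $S$ is the backward shift on $\ell^2$. The decomposition then becomes linear, and the three functionals reduce to Hilbert space inequalities (Section \ref{sec:shift}). The amplitudes are tied to the solution by a feedback term, in the manner of an observer in control theory \cite{Lu71}. The remainder is handled by weighted energy estimates (Section \ref{sec:weights}).

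\section{Entropy solutions and main theorem}

By A1 there are functions $q^1,q^2$ with $Dq^1=v^tDg$ and $Dq^2=v^tDf$. Near $0$, $q^1$ is a strictly convex function of $g(v)$. We use the following facts on \eqref{inv}, valid under A1, A2 and A4.

There is an $L^1$-Lipschitz semigroup of weak solutions with finite speed of propagation. Its domain $\mathcal D$ contains all $L^1$ functions of sufficiently small total variation, and its trajectories are the limits of Glimm's scheme \cite{Br00}. Every $L^1$-continuous weak solution with values in $\mathcal D$ that satisfies
\begin{equation}\label{entropy}
q^1(v)_x+q^2(v)_y\le0
\end{equation}
is a trajectory of this semigroup (Bressan and Guerra \cite{BG24}).

\begin{defi}
For data $\bar v$ with $\|\bar v\|_{L^\infty}+\mathrm{TV}(\bar v)$ small, the \emph{entropy solution} of \eqref{inv} is the semigroup trajectory. For non-integrable $\bar v$ it is defined by finite speed of propagation.
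\end{defi}

For a function $h$ on $\RR$ put $\tn{h}_\eps=\sum_{j=0}^6\eps^j\|\partial_y^jh\|_{L^1}$.

\begin{thm}\label{main}
Assume A1--A3. There are $\delta_0,\delta,\Lambda>0$ such that the following holds for all $\eps>0$ and all data with
\begin{equation}\label{data}
\|v_0\|_{L^\infty}+\tn{v_0'}_\eps\le\delta_0 .
\end{equation}
\begin{itemize}
\item[(i)] Problem \eqref{sys} has a solution $v\in C^2(\overline\Omega)$ with $\|v\|_{L^\infty}+\eps\|\nabla v\|_{L^\infty}\le\delta$. It is the only Lipschitz solution with this bound.
\item[(ii)] For all $x\ge0$,
\[
\|v_y(x,\cdot)\|_{L^1}+\frac1\eps\int_x^{x+\eps}\|v_x(x',\cdot)\|_{L^1}\,dx'\le\Lambda\tn{v_0'}_\eps .
\]
\item[(iii)] Two such solutions satisfy $\|v(x,\cdot)-\tilde v(x,\cdot)\|_{L^1}\le\Lambda\tn{v_0-\tilde v_0}_\eps$ for all $x\ge0$.
\item[(iv)] Assume also A4. If data $v_0^\eps$ satisfy \eqref{data} and converge to $\bar v$ in $L^1_{loc}$ as $\eps\to0$, then the solutions $v^\eps$ converge in $L^1_{loc}(\overline\Omega)$ to the entropy solution of \eqref{inv} with data $\bar v$.
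\end{itemize}
\end{thm}

\begin{rem}
(1) If $v_0^\eps$ is $\bar v$ mollified at scale $\eps$, then $\tn{(v_0^\eps)'}_\eps\le C\,\mathrm{TV}(\bar v)$. Hence \emph{every} entropy solution with sufficiently small BV data is a limit of solutions of \eqref{sys}, and in case (NS) a limit of steady Navier--Stokes flows. For such data the right side of (iii) is bounded by a constant times the $L^1$ distance of the unmollified data.

(2) In case (NS) let $u_2^\ast=0$, and let the data have $\rho,u_1$ even and $u_2$ odd in $y$. By uniqueness the solution has the same symmetry, so $u_2=\partial_yu_1=0$ on $y=0$. The theorem therefore also covers flow along a flat impermeable stress-free wall, including the reflection of weak oblique shocks.

(3) The theorem does not cover heat conduction, state-dependent viscosity or no-slip walls. It says nothing about the stability of these flows under time-dependent perturbations.
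\end{rem}

After rescaling $(x,y)$ we may assume $\eps=1$, and we then write $\tn{\cdot}$ for $\tn{\cdot}_1$. The proof uses parameters
\[
1\gg\omega\gg K\gg\gamma\gg\theta\gg\delta\gg\delta_0 ,
\]
each chosen small in terms of the system and the preceding ones. Constants $C$ and $O(\cdot)$ depend only on the system, and $C_K$ may also depend on $K$. The constant in $\lesssim$ may depend on $\omega,K,\gamma,\theta$, but not on $\delta$, $\delta_0$ or any length $T$.

\section{Weighted estimates}\label{sec:weights}

The letter $Q$ denotes a unit square in $\overline\Omega$ whose lower left corner $(x_Q,y_Q)$ has integer coordinates. A \emph{background} is a function $V$ with $\|V\|_{H^4(Q)}\le\delta$ for all $Q$; thus $\|V\|_{C^2}\le C\delta$. Put $A^1=Dg(V)$, $A^2=Df(V)$, $A^1_0=Dg(0)$, and
\[
L_V=A^k\partial_k-B^{kl}\partial_k\partial_l,\qquad J^k=A^k-B^{kl}\partial_l,\qquad \cL_V=\partial_kJ^k=L_V+(\partial_kA^k).
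\]
The equation in \eqref{sys} is $L_vv=0$, and its linearization is $\cL_v$.

A \emph{weight} is a positive, locally Lipschitz function $\phi$ with $|\phi_y|\le\theta\phi$ and $-2\omega\phi\le\phi_x\le\theta\phi$. We use
\begin{align*}
\phi_Q&=\exp\big(-\theta|y-y_Q|-\theta(x_Q-x)_+-2\omega(x-x_Q)_+\big),\\
\psi_{\kappa,y_0}&=\exp\big(-\kappa x-\theta|y-y_0|\big),\qquad \omega/4\le\kappa\le2\omega .
\end{align*}
Given a weight, we write
\[
\|E\|=\|\phi E\|_{L^2(\Omega)},\qquad \|E\|_m=\sum_{j\le m}\|\partial_y^jE\|,\qquad \|E\|_{H^m}=\sum_{|\alpha|\le m}\|\partial^\alpha E\|.
\]
For boundary data we write $|E_0|_m=\sum_{j\le m}\|\phi(0,\cdot)\partial_y^jE_0\|_{L^2(\RR)}$. The unweighted version of $\|\cdot\|_m$ on a square is $\|\cdot\|_{m,Q}$. We fix a smooth $\chi$ with $0\le\chi\le1$, $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$, and put $\chi_T(x)=\chi(x-T)$.

\begin{lem}\label{energy}
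Let $V$ be a background, $\phi$ a weight and $\gamma'\in\{0,\gamma\}$. Suppose that
\[
L_VE+\gamma'A^1_0E=\Phi+\partial_k\Psi^k,\qquad (\Psi^k)^\I=0,\qquad E(0,\cdot)=0 ,
\]
and that $\|E\|_{H^1}$ and the norms below are finite. With $d=\gamma'+(\phi_x/\phi)_-$,
\begin{align}
\|\sqrt d\,E\|^2+\|\nabla E^\II\|^2&\le C\big(\|\Phi\|\|E\|+\|\Psi\|^2+\theta\|E\|^2\big),\label{e0}\\
\|\nabla E\|+\|\nabla E^\II\|_1&\le C\big(\|\nabla E^\II\|+\gamma'\|E\|+\|\Phi\|_1+\|\Psi\|_1\big).\label{e1}
\end{align}
If $\gamma'=0$ and $\Psi=0$, then for $1\le m\le4$
\begin{equation}\label{em}
\|E\|_{H^m}\le C\big(\|E\|+\|\Phi\|_{H^m}\big).
\end{equation}
\end{lem}

\begin{proof}
As usual, the computations are justified by mollification in $y$ \cite{F58}. Multiply the equation by $\phi^2E$ and integrate by parts. The $A^k$ are symmetric, $A^1>0$ and $|\nabla A^k|\le\theta$. So the first-order terms and the damping dominate a positive multiple of $\|\sqrt dE\|^2$, up to $C\theta\|E\|^2$. The second-order terms dominate a positive multiple of $\|\nabla E^\II\|^2$, up to
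$C\|\nabla E^\II\|(\sqrt\omega\,\|\sqrt dE\|+\theta\|E\|)$, because $(\phi_x/\phi)_-\le\sqrt{2\omega d}$. The term with $\Psi$ is at most $C\|\Psi\|(\|\nabla E^\II\|+\|\sqrt dE\|+\theta\|E\|)$. This gives \eqref{e0}.

Applying \eqref{e0} to $E_y$ yields
\begin{equation}\label{e01}
\|\nabla E^\II_y\|^2\le C\big(\|\Phi\|_1\|\nabla E\|+\|\Psi\|_1^2+\theta\|\nabla E\|^2\big).
\end{equation}
In case (E) this proves \eqref{e1}. In case (NS) we also need a compensating estimate of the type in \cite{SK85}. Write $q=E^\I$ and $\beta=u_2/u_1$, with $\rho,u$ taken at $V$. The first column of $A^2-\beta A^1$ is $(0,-\beta\rho,\rho)^t$. The first and the last equation therefore give
\[
q_x+\beta q_y=h_1,\qquad \rho q_y=\partial_k\Gamma^k+h_2 ,
\]
where $\Gamma^k$ is the last entry of $B^{kl}\partial_lE+\Psi^k$, and $\|h_1\|+\|h_2\|\le C(\|\nabla E^\II\|+\gamma'\|E\|+\|\Phi\|)$. Multiply the second relation by $\phi^2q_y$. Since $q(0,\cdot)=0$,
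\[
\int\phi^2q_y\Gamma^1_x=\int\phi^2q_x\Gamma^1_y+\int\Gamma^1\big((\phi^2)_yq_x-(\phi^2)_xq_y\big).
\]
Hence $\|\nabla q\|\le C(\|\Gamma\|_1+\|h_1\|+\|h_2\|)$. Combined with \eqref{e01} and Young's inequality, this gives \eqref{e1}.

For \eqref{em}, start from $\|\nabla E^\II\|\le C(\|E\|+\|\Phi\|)$ and apply \eqref{e1} successively to $\partial_y^jE$, $0\le j<m$. The commutators contribute at most $C\delta\|E\|_{H^m}$, since multiplication maps $H^3(Q)\times H^{m-1}(Q)$ to $H^{m-1}(Q)$. This bounds all derivatives containing at most one $\partial_x$. The rows $\II$ of the equation can be solved for $E^\II_{xx}$, and the row $\I$ for $E^\I_x$. The remaining derivatives follow by induction on the number of $x$-derivatives. Finally absorb $C\delta\|E\|_{H^m}$.
\end{proof}

\begin{lem}\label{solve}
Let $\phi=\psi_{\kappa,y_0}$, and let $\cC$ be a matrix function with $|\cC|\le C\delta$. Every solution of
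\[
L_VE+\cC E=\Phi,\qquad E(0,\cdot)=E_0
\]
with $\|E\|_{H^1}<\infty$ satisfies $\|E\|\lesssim\|\Phi\|+|E_0|_2$. Suppose that $\|\cC\|_{H^3(Q)}\le C\delta$ for all $Q$ and $1\le m\le3$, or that $\cC=0$ and $m=4$. Then there is a unique solution with
\[
\|E\|_{H^m}\lesssim\|\Phi\|_{H^m}+|E_0|_{m+2},
\]
whenever the right side is finite. It does not depend on $\kappa$ or $y_0$.
\end{lem}

\begin{proof}
Subtract $\chi(x)E_0(y)$. Since $d=\kappa\gg\theta+\delta$, the estimates follow from \eqref{e0} and \eqref{em}. The weak formulation is coercive on test functions whose part $\II$ vanishes at $x=0$: the computation is that of \eqref{e0}, and the boundary term of the part $\I$ is nonnegative because $A^1>0$. Lions' version of the Lax--Milgram lemma \cite{L61} gives a weak solution. For smooth coefficients and data its regularity follows by mollification in $y$ \cite{F58} and from the equation. The general case follows by approximation, using the estimate. Uniqueness for $\kappa=2\omega$ gives the last statement.
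\end{proof}

In particular, for $\Phi=0$,
\begin{equation}\label{crude}
\|E\|_{H^m(Q)}\lesssim e^{\omega x_Q/4}\sum_{j\in\mathbb Z}e^{-\theta|j-y_Q|}\|E_0\|_{H^{m+2}(j,j+1)} .
\end{equation}
We denote by $\cU(V)$ the solution of $L_VU=0$, $U(0,\cdot)=v_0$. The rest of the proof serves to remove the exponential growth in \eqref{crude}.

\section{Shift operators and interaction estimates}\label{sec:shift}

Let $\HH=\ell^2(\NN_0;\RR)$, $S(z_0,z_1,\dots)=(z_1,z_2,\dots)$ and $\be_0=(1,0,\dots)$. Write $[\bz]=z_0$ for the first entry of a sequence. Then $\|S\|=1$, $SS^\ast=\mathrm{id}$ and $S\be_0=0$. Put
\[
\Sigma_i=\lambda_i+KS,\qquad X_i=\partial_x+\Sigma_i\partial_y .
\]
Let $\sigma_0>0$ depend only on the system. If $h$ is bounded and holomorphic on $|\sigma-\lambda_i|<\sigma_0$ and real for real $\sigma$, its Taylor series defines $h(\Sigma_i)$. This calculus is multiplicative, $\|h(\Sigma_i)\|\le C\sup|h|$, and $h(\Sigma_i)\be_0=h(\lambda_i)\be_0$. Vector- and matrix-valued $h$ are treated entrywise.

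In this section $P_i(x,y;\sigma)$ are scalar functions of this kind, continuous in $(x,y)$, with
\begin{equation}\label{P}
P_i(x,y;\sigma)=-\frac{\sigma-\lambda_i}{\mu_i}+O\big(|\sigma-\lambda_i|^2+\delta\big).
\end{equation}
When $P_i$ acts on a sequence, it is evaluated at $\Sigma_i$.

\begin{defi}
An \emph{$i$-amplitude} on $[0,T]$ is a function $\bz\in W^{1,1}((0,T)\times\RR;\HH)$ with $\bz(0,\cdot)=0$. Its \emph{defects} and its \emph{cost} are
\[
\ba=X_i\bz,\qquad \bb=\bz_y-P_i\bz,\qquad \langle\bz\rangle_T=\int_0^T\!\!\int_\RR\big(|\ba|+|\bb|\big)\,dy\,dx .
\]
\end{defi}

To see the meaning, let $\bz$ be a scalar function times $e_s=(1,s,s^2,\dots)$, $|s|<1$. Then $\Sigma_i\bz=\sigma\bz$ with $\sigma=\lambda_i+Ks$. The defects vanish when that function is a travelling wave of slope $\sigma$ with logarithmic derivative $P_i(\cdot\,;\sigma)$. We drop the index $i$ where possible.

\begin{lem}\label{line}
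Fix $x$. Let $\bD\in W^{1,1}(\RR)$ take values in $\HH$, or in $\HH\otimes\HH$ with $S$ acting on one factor. Put $\bb=\bD_y-P\bD$. Where $\bD\ne0$ define
\[
\hat\bD=\bD/|\bD|,\qquad s=\langle\hat\bD,S\hat\bD\rangle,\qquad\tau=(S-s)\hat\bD,
\]
and set these to zero elsewhere. Then
\begin{gather}
\langle\hat\bD,\Sigma\bD_y\rangle\ge\partial_y\big((\lambda+Ks)|\bD|\big)+\frac{K^2}{2\mu}|\bD||\tau|^2-|\bb|\quad\text{a.e.},\label{diss}\\
\int_{\{|s|\ge1/2\}}|\bD|\,dy\lesssim\int_\RR\big(|\bD||\tau|^2+|\bb|\big)\,dy .\label{steep}
\end{gather}
\end{lem}

\begin{proof}
The functions $|\bD|$, $s|\bD|$ and $\vartheta(s)|\bD|$ below are Lipschitz functions of $\bD$. Their $y$-derivatives vanish a.e.\ on $\{\bD=0\}$, so it suffices to compute where $\bD\neq0$.

By \eqref{P} and Cauchy's estimates, the Taylor coefficients of $P$ at $\lambda$ satisfy $p_0=O(K^2)$, $p_1=-1/\mu+O(K)$ and $|p_m|\le C\sigma_0^{-m}$. Since $S^m-s^m=(S^{m-1}+\dots+s^{m-1})(S-s)$,
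\[
P(\Sigma)\hat\bD=P(\lambda+Ks)\hat\bD-\frac K\mu\tau+O(K^2|\tau|).
\]
The vector $\tau$ is orthogonal to $\hat\bD$, and $|\tau|\le1$. Splitting $\bD_y=P\bD+\bb$ into its parts orthogonal and parallel to $\hat\bD$ gives
\begin{equation}\label{polar}
\begin{aligned}
|\bD|\,\hat\bD_y&=-\tfrac K\mu|\bD|\tau+O\big(K^2|\bD||\tau|+|\bb|\big),\\
|\bD|_y&=-\tfrac K\mu\big(s+O(K)\big)|\bD|+O(|\bb|).
\end{aligned}
\end{equation}
Now \eqref{diss} follows from
\[
\langle\hat\bD,\Sigma\bD_y\rangle=\partial_y\langle\hat\bD,\Sigma\bD\rangle-\langle\hat\bD_y,\Sigma\bD\rangle
=\partial_y\big((\lambda+Ks)|\bD|\big)-K|\bD|\langle\hat\bD_y,\tau\rangle .
\]

For \eqref{steep} let $\vartheta(s)=\operatorname{sgn}(s)(|s|-\frac14)_+^2$, so that $\vartheta'^2=4|\vartheta|$. The integral of $\partial_y(\vartheta(s)|\bD|)$ is zero, and $|s_y|\le2|\hat\bD_y|$. Hence \eqref{polar} gives
\[
\frac K{8\mu}\int|\vartheta(s)||\bD|\le CK\int|\vartheta(s)|^{1/2}|\bD||\tau|+C\int|\bb| .
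\]
Young's inequality completes the proof.
\end{proof}

On $\HH\otimes\HH$ we mark the factor on which $S$ acts by a subscript $1$ or $2$. We write $\bD^t$ for the tensor with the factors exchanged, and $\bz\wedge\bz'=\bz\otimes\bz'-\bz'\otimes\bz$.

\begin{lem}\label{algebra}
If $\hat\bD\in\HH\otimes\HH$ is a unit vector with $|\hat\bD+\hat\bD^t|\le1$, then $\max(|s_1|,|s_2|)\ge\frac12$ or $|\tau_1|+|\tau_2|\ge\frac18$.
\end{lem}

\begin{proof}
Suppose that both alternatives fail. For $|s|\le\frac12$, the operator $S-s$ has kernel $\RR e_s$ and the right inverse $S^\ast(1-sS^\ast)^{-1}$, of norm at most $2$. So the orthogonal projection $\bD'$ of $\hat\bD$ onto $\RR\,e_{s_1}\otimes e_{s_2}$ satisfies $|\hat\bD-\bD'|\le2|\tau_1|+2|\tau_2|<\frac14$. Since $\langle\bD',\bD'^t\rangle\ge0$, we get $\langle\hat\bD,\hat\bD^t\rangle>-\frac12$. Thus $|\hat\bD+\hat\bD^t|^2>1$, a contradiction.
\end{proof}

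The next three estimates take the place of the length, transversal and area functionals of \cite{BB05}.

\begin{prop}\label{inter}
Let $\bz$ be an $i$-amplitude and $\bz'$ a $j$-amplitude on $[0,T]$. Then
\begin{align}
\|\bz(x,\cdot)\|_{L^1}&\le\langle\bz\rangle_x&&\text{for }x\le T,\label{length}\\
\int_0^T\!\!\int_\RR|\bz||\bz'|&\lesssim\langle\bz\rangle_T\langle\bz'\rangle_T&&\text{if }i\ne j,\label{trans}\\
\int_0^T\!\!\int_\RR|\bz\wedge\bz'|&\lesssim\langle\bz\rangle_T\langle\bz'\rangle_T&&\text{if }i=j.\label{area}
\end{align}
\end{prop}

\begin{proof}
We have $|\bz|_x=\langle\hat\bz,\ba-\Sigma_i\bz_y\rangle$, so \eqref{diss} gives
\[
|\bz|_x+\big((\lambda_i+Ks)|\bz|\big)_y\le|\ba|+|\bb| .
\]
Integration proves \eqref{length}.

Let $\lambda_i>\lambda_j$. By the same inequality, the $x$-derivative of Glimm's functional $\iint_{y<y'}|\bz(x,y)||\bz'(x,y')|\,dy\,dy'$ is at most
\[
-(\lambda_i-\lambda_j-2K)\int|\bz||\bz'|+\langle\bz'\rangle_T\int(|\ba|+|\bb|)+\langle\bz\rangle_T\int(|\ba'|+|\bb'|).
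\]
This proves \eqref{trans}.

For $i=j$ consider
\[
\bD(x,y,y')=\bz(x,y)\otimes\bz'(x,y')-\bz'(x,y)\otimes\bz(x,y').
\]
Here the subscripts $1,2$ refer to the tensor factors. By \eqref{length}, the three functions
\[
\bD_x+\Sigma_1\bD_y+\Sigma_2\bD_{y'},\qquad \bb_1=\bD_y-P(x,y;\Sigma_1)\bD,\qquad\bb_2=\bD_{y'}-P(x,y';\Sigma_2)\bD
\]
have $L^1$ norms at most $C\langle\bz\rangle_T\langle\bz'\rangle_T$ on $(0,T)\times\RR^2$. Apply \eqref{diss} in $y$ and in $y'$, integrate, and use $\bD(0,\cdot)=0$. We find
\[
\iiint|\bD|\big(|\tau_1|^2+|\tau_2|^2\big)\lesssim\langle\bz\rangle_T\langle\bz'\rangle_T .
\]
Put $h=(|\bD|-|\bD+\bD^t|)_+$. Lemma \ref{algebra} and \eqref{steep}, used in each of the two variables, show that
\[
\iiint_{\{h>0\}}|\bD|\lesssim\langle\bz\rangle_T\langle\bz'\rangle_T .
\]
On $y=y'$ the tensor $\bD$ is antisymmetric, so $h=|\bz\wedge\bz'|$ there. Therefore
\[
|\bz\wedge\bz'|(x,y)\le\int|h_{y'}|\,dy'\le3\int_{\{h>0\}}|\bD_{y'}|\,dy'\le C\int\big(\mathbf 1_{\{h>0\}}|\bD|+|\bb_2|\big)\,dy' .
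\]
Integrating in $(x,y)$ gives \eqref{area}.
\end{proof}

\section{Vanishing dissipation: Proof of main theorem}

\subsection{Travelling modes}

Let $V$ be a background and $A_\nu=A^2-\sigma A^1$. For an $\HH$-valued function $\bz$ attached to the family $i$, put
\begin{equation}\label{null}
\bn=V_x\otimes\bz+V_y\otimes\Sigma_i\bz\in\RR^n\otimes\HH .
\end{equation}
This vanishes if $V$ is a travelling wave of slope $\sigma$ and $\Sigma_i\bz=\sigma\bz$. For a function $h(V,\sigma)$, the chain rule gives
\begin{equation}\label{chain}
(X_ih)\bz=\sum_{m=1}^n(\partial_{v_m}h)(V,\Sigma_i)\,\bn_m ,
\end{equation}
where $\bn_m\in\HH$ are the components of $\bn$, and $X_ih$ is $h_x+\sigma h_y$ evaluated at $\sigma=\Sigma_i$.

\begin{lem}\label{modes}
There is $\sigma_0>0$ with the following property. For every background there are bounded holomorphic maps $\sigma\mapsto R_i\in C_b^2(\overline\Omega;\mathbb C^n)$ and $\sigma\mapsto P_i\in C^2_b(\overline\Omega)$ on $|\sigma-\lambda_i|<\sigma_0$, real for real $\sigma$, such that
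\begin{equation}\label{ode}
B_\nu(\partial_yR_i+P_iR_i)=A_\nu R_i .
\end{equation}
They differ by $O(\delta)$ in $C^2$ from the functions $R_i^0(\sigma)$, $P_i^0(\sigma)$ belonging to $V=0$. Moreover $R_i^0(\lambda_i)=r_i$, and \eqref{P} holds. For every weight and every $\bz$ with $\|\bz\|_1<\infty$,
\begin{equation}\label{XR}
\|(X_iR_i)\bz\|_1+\|(X_iP_i)\bz\|\le C\big(\|\bn\|_1+\delta\|\bb\|\big),\qquad \bb=\bz_y-P_i\bz .
\end{equation}
\end{lem}

\begin{proof}
\emph{Case (NS).} Put $u_\nu=u\cdot\nu$ and $\nu^2=1+\sigma^2$. Up to a constant factor, take $R=(c^2\dot\rho/\rho-u\cdot\dot u,\ \dot u)$ with
\begin{equation}\label{table}
\begin{aligned}
&\text{acoustic:}&\dot u&=\nu,&\dot\rho&=-\frac{\rho\nu^2}{u_\nu},&P&=\frac{\rho(u_\nu^2-c^2\nu^2)}{(\eta+\zeta)\nu^2u_\nu},\\
&\text{streamline:}&\dot u&=(1,\sigma),&\dot\rho&=0,&P&=\frac{\rho u_\nu}{\eta\nu^2}.
\end{aligned}
\end{equation}
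In both cases $\dot\rho u_\nu+\rho\,\dot u\cdot\nu=0$. Hence
\[
A_\nu R=(0,\ \rho u_\nu\dot u+c^2\dot\rho\,\nu),\qquad B_\nu R=(0,\ \eta\nu^2\dot u+\zeta(\nu\cdot\dot u)\nu).
\]
Also $B_\nu R_y=0$, because $\dot u$ depends only on $\sigma$. This gives \eqref{ode}, and \eqref{XR} follows from \eqref{chain}.

\emph{Case (E).} Let $\cA=B_\nu^{-1}A_\nu$, and let $\cA_0$ be its value at $V=0$, $\sigma=\lambda_i$. This matrix is self-adjoint for the scalar product defined by $B_\nu$, and its kernel is $\RR r_i$. Put $r^\sharp=B_\nu r_i/\mu_i$ at $\sigma=\lambda_i$. On the orthogonal complement of $r^\sharp$, the eigenvalues of $\cA_0$ are real and nonzero. So on this subspace $\partial_y-\cA_0$ is inverted by convolution with an exponentially decaying kernel. For $R=r_i+R'$ with $r^\sharp\cdot R'=0$, equation \eqref{ode} reads
\[
P=r^\sharp\cdot(\cA-\cA_0)R,\qquad(\partial_y-\cA_0)R'=(\cA-\cA_0-P)R .
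\]
The contraction principle in the algebra $C_b^2$ gives a solution that is holomorphic in $\sigma$ and Lipschitz in $\cA$.

Apply $X$ to \eqref{ode} and to the formula for $P$. For $\mathbf k=(XR)\bz$, which satisfies $r^\sharp\cdot\mathbf k=0$, we obtain
\begin{align*}
(XP)\bz&=r^\sharp\cdot(X\cA)R\bz+r^\sharp\cdot(\cA-\cA_0)\mathbf k,\\
(\partial_y-\cA_0)\mathbf k&=(\cA-\cA_0)\mathbf k+(X\cA)R\bz-R(XP)\bz+(XR)\bb .
\end{align*}
Here $\|\cA(V,\Sigma)-\cA_0\|\le CK$, $\|XR\|\le C\delta$ in operator norm, and $|(X\cA)R\bz|\le C|\bn|$ by \eqref{chain}. The convolution is bounded in the weighted norms, and \eqref{XR} follows.

In both cases $P_i^0(\lambda_i)=0$. Differentiate $P_i^0B_\nu R_i^0=A_\nu R_i^0$ at $\sigma=\lambda_i$ and multiply by $r_i$. This gives $\mu_i\,\partial_\sigma P_i^0(\lambda_i)=-1$, hence \eqref{P}.
\end{proof}

\subsection{Decomposition of linearized solutions}\label{sec:dec}

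Let $\cC$ satisfy $\|\cC\|_{H^3(Q)}\le C\delta$ for all $Q$. Let $Z$ be the solution from Lemma \ref{solve} of
\begin{equation}\label{lin}
\cL_VZ=\cC Z,\qquad Z(0,\cdot)=Z_0,\qquad\tn{Z_0}<\infty .
\end{equation}
We define $\HH$-valued functions $\bz_1,\dots,\bz_n$ by $\bz_i(0,\cdot)=0$ and
\begin{equation}\label{obs}
\begin{gathered}
\ba_i:=X_i\bz_i=\mu_i\partial_y\bb_i-K^2S^\ast\bb_i+\gamma\,(r_i\cdot A^1_0E)\,\be_0,\\
\text{where}\qquad\bb_i=\partial_y\bz_i-P_i\bz_i,\qquad E=Z-\sum_j[R_j\bz_j].
\end{gathered}
\end{equation}
This is a linear parabolic system, with $x$ as time and $Z$ as a given source. It consists of the operators $\partial_x+\lambda_i\partial_y-\mu_i\partial_y^2$ and of terms of order at most one in $\partial_y$, whose coefficients are $O(K)$ in $C^1$. As $K\ll\omega$, the standard energy estimate gives a solution with
\[
\|\bz_i\|_3+\|\partial_x\bz_i\|_1\lesssim\|Z\|_1\qquad\text{for }\phi=\psi_{\omega/4,y_0}.
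\]
Combine this with Lemma \ref{solve} and sum over $y_0\in\mathbb Z$. We see that for each of the functions estimated below, the norms on the squares with $x_Q=x$ have sum $\lesssim e^{\omega x/4}\tn{Z_0}$. So all norms that we absorb are finite, and $\bz_i$ is an $i$-amplitude on every $[0,T]$. Let $\bn_i$ be the tensor \eqref{null} formed with $\bz_i$.

\begin{lem}\label{resid}
For every weight $\phi=\phi_Q$,
\[
\|E\|+\|\nabla E\|+\sum_i\big(\|\ba_i\|_1+\|\bb_i\|_2\big)\lesssim|Z_0|_3+\|\cC Z\|_1+\sum_i\|\bn_i\|_1 .
\]
\end{lem}

\begin{proof}
\emph{Step 1: the defects.} Drop the index $i$ and put $e=r_i\cdot A_0^1E$. Since $\Sigma$ commutes with $P$,
\[
X\bb=(\partial_y-P)\ba-(XP)\bz .
\]
Write $P(\Sigma)=-KS/\mu+P'$ with $\|P'\|\le CK^2$, and insert \eqref{obs}. The terms $KS\bb_y$ cancel, and $SS^\ast=\mathrm{id}$ gives
\begin{align*}
\bb_x+\lambda\bb_y-\mu\bb_{yy}+\frac{K^3}\mu\bb={}&-(\mu P'+K^2S^\ast)\bb_y+K^2P'S^\ast\bb\\
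&+\gamma\big(e_y-P(\cdot\,;\lambda)e\big)\be_0-(XP)\bz .
\end{align*}
Also $\bb(0,\cdot)=0$ and $P(\cdot\,;\lambda)=O(\delta)$. Test with $\phi^2\bb$. The first two terms on the right contribute at most $\frac\mu2\|\bb_y\|^2+CK^4\|\bb\|^2$, and are absorbed. So are the terms containing $\nabla\phi$ that have the wrong sign, because $\theta\ll K^3$. Then test with $-\partial_y(\phi^2\bb_y)$. Using \eqref{XR} we get
\begin{equation}\label{best}
\|\bb\|_2\le C_K\big(\gamma\|E_y\|+\gamma\delta\|E\|+\|\bn\|_1\big).
\end{equation}

\emph{Step 2: the remainder.} Put $\bh=X(R\bz)=(XR)\bz+R\ba$. We have $\partial_l=\nu_l\partial_y+\delta_{l1}X$ and $\cL_V=XJ^1+\partial_y\,\nu_kJ^k$, where $\sigma=\Sigma$ in $\nu$. With \eqref{ode} this gives
\begin{align}
\nu_kJ^k(R\bz)&=-B_\nu R\bb-\nu_kB^{k1}\bh,\label{flux}\\
\cL_V(R\bz)&=(XA^1)R\bz+A^1\bh-B^{1l}\partial_l\bh-\partial_y\big(B_\nu R\bb+\nu_kB^{k1}\bh\big).\label{LW}
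\end{align}
The last two terms in \eqref{LW} are divergences with vanishing part $\I$. Since $[R_i\be_0]=r_i+O(\delta)$ in $C^1$ and $E=\sum_i(r_i\cdot A^1_0E)r_i$, the feedback terms in \eqref{obs} contribute $\gamma A^1_0E+O(\delta)E$ to $\sum_i[A^1\bh_i]$. Subtracting the first entries of \eqref{LW} from \eqref{lin}, we therefore obtain
\[
L_VE+\gamma A^1_0E=\Phi+\partial_k\Psi^k,\qquad(\Psi^k)^\I=0,\qquad E(0,\cdot)=Z_0 .
\]
By \eqref{chain} and \eqref{XR}, with $\beta=\sum_i(\|\bb_i\|_2+\|\bn_i\|_1)$,
\[
\|\Phi\|_1\le C\big(\beta+\|\cC Z\|_1+\delta\|E\|_1\big),\qquad\|\Psi\|_1\le C\big(\beta+\gamma\|E\|_1\big).
\]
Apply \eqref{e0} and \eqref{e1} to $E-\chi(x)Z_0(y)$. As $\theta\ll\gamma$, the quantity $\mathcal E=\gamma\|E\|+\gamma^{1/2}\|\nabla E\|$ satisfies
\begin{align*}
\mathcal E&\le C\big(\|\Phi\|_1+\gamma^{1/2}\|\Psi\|_1+|Z_0|_3\big)\\
&\le C\big(\beta+\|\cC Z\|_1+|Z_0|_3\big)+C\big(\delta/\gamma+\gamma^{1/2}\big)\mathcal E .
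\end{align*}
By \eqref{best}, $\beta\le C_K(\gamma^{1/2}\mathcal E+\sum_i\|\bn_i\|_1)$. Since $\gamma$ is small in terms of $K$, all multiples of $\mathcal E$ on the right are absorbed. The bounds for $\bb_i$ and $\ba_i$ follow from \eqref{best} and \eqref{obs}.
\end{proof}

\subsection{The uniform estimate}

To obtain a substitute for local existence, we switch off the nonlinearity beyond a given distance. From now on $v_0$ satisfies \eqref{data}.

\begin{defi}
Let $T_0\in\NN_0\cup\{\infty\}$, and put $\chi_\infty=1$. We call $U$ a \emph{solution of length $T_0$} if $V=\chi_{T_0}U$ is a background, $U=\cU(V)$, and $\|U\|_{H^4(Q)}\le\delta$ whenever $x_Q\le T_0$.
\end{defi}

Differentiate $L_VU=0$ with respect to $y$ and use the symmetry of $D^2g$. This shows that $Z=U_y$ solves \eqref{lin} with $Z_0=v_0'$ and
\[
\cC=\chi_{T_0}'\,D^2g(V)(U,\cdot),
\]
which vanishes for $x\le T_0$.

\begin{prop}\label{uniform}
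Let $U$ be a solution of length $T_0$. Let $Z$ solve \eqref{lin} with some $\cC$ that vanishes for $x\le T_0$. Then for all $x\ge0$
\[
\|Z(x,\cdot)\|_{L^1}\lesssim e^{\omega(x-T_0)_+}\tn{Z_0}.
\]
If $T_0=\infty$, then also $\int_x^{x+1}\|U_x(x',\cdot)\|_{L^1}\,dx'\lesssim\tn{v_0'}$.
\end{prop}

\begin{proof}
For an integer $0\le T\le T_0$ put
\begin{gather*}
w(x)=e^{-\omega(x-T)_+},\qquad\cN_m(F)=\sum_Qw(x_Q)\|F\|_{m,Q},\\
M_T(Z)=\cN_0(E)+\cN_0(\nabla E)+\sum_i\big(\cN_1(\ba_i)+\cN_2(\bb_i)+\cN_1(\bn_i)\big).
\end{gather*}
This is finite by Section \ref{sec:dec}. The decomposition itself does not depend on $T$, so $M_{T+1}\le2M_T$. We denote the amplitudes and the remainder of $U_y$ by $\bv_i$ and $E^U$.

\emph{Step 1: summation.} We have $\sum_Qw(x_Q)\phi_Q(x_{Q'},y_{Q'})\lesssim w(x_{Q'})$ for every square $Q'$. So an estimate that holds for all weights $\phi_Q$ implies the same estimate for the norms $\cN_m$. Lemma \ref{resid} gives
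\begin{equation}\label{M1}
M_T(Z)\lesssim\tn{Z_0}+\cN_1(\cC Z)+\sum_i\cN_1(\bn_i).
\end{equation}

\emph{Step 2: the amplitudes.} By \eqref{length} and the monotonicity of $w$,
\begin{equation}\label{zL1}
\sup_xw(x)\|\bz_i(x,\cdot)\|_{L^1}+\int_T^\infty w(x)\|\bz_i(x,\cdot)\|_{L^1}\,dx\lesssim M_T(Z).
\end{equation}
Since $\|E(x,\cdot)\|_{L^1}$ is bounded by the $W^{1,1}$ norm of $E$ on a strip of width one, also
\begin{equation}\label{ZL1}
w(x)\|Z(x,\cdot)\|_{L^1}\lesssim M_T(Z).
\end{equation}
The embedding $W^{1,1}(Q)\subset L^2(Q)$ shows that, for a function with values in a Hilbert space,
\begin{equation}\label{local}
|\nabla\bD|\le C|\bD|+e\quad\Longrightarrow\quad\|\bD\|_{H^1(Q)}\le C\big(\|\bD\|_{L^1(Q)}+\|e\|_{L^2(Q)}\big).
\end{equation}
Apply this to $\bz_i$, using $\bz_y=P\bz+\bb$ and $\bz_x=\ba-\Sigma\bz_y$. These relations also bound $\bz_{xy}$. We obtain
\[
\|\bz_i\|_{L^\infty_xH^1_y(Q)}\le C\big(\|\bz_i\|_{L^1(Q)}+\|\ba_i\|_{1,Q}+\|\bb_i\|_{1,Q}\big).
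\]
With \eqref{zL1} this yields
\begin{equation}\label{zsup}
\sup_{x_Q<T}\|\bz_i\|_{L^\infty_xH^1_y(Q)}+\sum_{x_Q\ge T}w(x_Q)\|\bz_i\|_{1,Q}\lesssim M_T(Z).
\end{equation}
Hence the squares with $x_Q\ge T$ contribute $\lesssim\delta M_T(Z)$ to the right side of \eqref{M1}. This includes all of $\cN_1(\cC Z)$.

\emph{Step 3: the derivative $U_x$.} Put
\[
Y=U_x+\sum_j[\Sigma_jR_j\bv_j],\qquad\bh_j=X_j(R_j\bv_j).
\]
Then $Y_y=E^U_x+\sum_j[\bh_j]$. The equation $L_VU=0$ can be written as $J^1U_x+J^2U_y=0$. Therefore
\[
A^1Y-B^{11}Y_x=B^{12}Y_y-J^2E^U-\sum_j\big[\nu_kJ^k(R_j\bv_j)\big],
\]
and the last term is given by \eqref{flux}. Test with $\phi_Q^2Y$. As $B^{11}$ is symmetric and nonnegative, the boundary term has the good sign, and the derivative of the weight costs at most $C\omega\|Y\|^2$. So $\|Y\|_1$ is bounded by the norms $\|\cdot\|$ of $E^U$, $\nabla E^U$, the $\bh_j$ and the defects of the $\bv_j$. With \eqref{XR} and summation,
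\begin{equation}\label{Y}
\cN_1(Y)\lesssim M_T(U_y).
\end{equation}

\emph{Step 4: the squares with $x_Q<T$.} Here $V=U$. Let $\pi_j=[R_j\,\cdot\,]:\HH\to\RR^n$, which is bounded in $C^1$. Inserting the decompositions of $U_x$ and $U_y$ into \eqref{null} gives
\[
\bn_i=Y\otimes\bz_i+E^U\otimes\Sigma_i\bz_i+\sum_j(\pi_j\otimes\mathrm{id})\big(\bv_j\otimes\Sigma_i\bz_i-\Sigma_j\bv_j\otimes\bz_i\big).
\]
By \eqref{zsup} and \eqref{Y}, the first two terms contribute $\lesssim M_T(U_y)M_T(Z)$ to $\cN_1(\bn_i)$. For $j\ne i$, the last bracket is a constant operator applied to $\bv_j\otimes\bz_i$. For $j=i$ it equals
\[
(\mathrm{id}\otimes\Sigma_i)(\bv_i\wedge\bz_i)+\bz_i\wedge\Sigma_i\bv_i ,
\]
and $\Sigma_i\bv_i$ is an $i$-amplitude whose defects are $\Sigma_i$ times those of $\bv_i$.

Let $\bD$ be any of the tensors $\bv_j\otimes\bz_i$ ($j\neq i$), $\bv_i\wedge\bz_i$, $\bz_i\wedge\Sigma_i\bv_i$. By Proposition \ref{inter},
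\[
\int_0^T\!\!\int_\RR|\bD|\lesssim M_T(U_y)M_T(Z).
\]
Let the subscripts $1,2$ refer to the tensor factors. Then $\bD_y-(P_1+P_2)\bD$ and $\bD_x+(\Sigma_1P_1+\Sigma_2P_2)\bD$ are sums of products of a defect of one amplitude with the other amplitude. By \eqref{zsup}, the $L^2(Q)$ norms of these products have sum $\lesssim M_T(U_y)M_T(Z)$. Now \eqref{local} gives
\[
\sum_{x_Q<T}\|\bD\|_{1,Q}\lesssim M_T(U_y)M_T(Z).
\]

\emph{Step 5: conclusion.} Insert these bounds into \eqref{M1} and absorb the multiple of $\delta M_T(Z)$. We get
\beg{equation}\label{closed}
M_T(Z)\le C_1\tn{Z_0}+C_1M_T(U_y)M_T(Z),
\end{equation}
with $C_1\lesssim1$. For $T=0$ the last term is absent, so $M_0(U_y)\le C_1\delta_0$. If $M_T(U_y)\le2C_1\delta_0$ and $T+1\le T_0$, then $C_1M_{T+1}(U_y)\le4C_1^2\delta_0\le\frac12$. So \eqref{closed} gives $M_{T+1}(U_y)\le2C_1\delta_0$. By induction, $M_T(Z)\le2C_1\tn{Z_0}$ for all $T\le T_0$. The claims follow from \eqref{ZL1}, \eqref{Y} and \eqref{zL1}.
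\end{proof}

\subsection{Existence}

Let $U$ be a solution of finite length $T$. Constants solve $L_VU=0$, so \eqref{crude} shows that $U(x,y)\to v_0(-\infty)$ as $y\to-\infty$. Proposition \ref{uniform}, applied to $U_y$, then gives $|U|\lesssim\delta_0e^{\omega(x-T)_+}$. Apply \eqref{em} with the weight $\phi_Q$ to $U-\chi(x)v_0(y)$. We obtain
\begin{equation}\label{ind}
\|U\|_{H^4(Q)}\le C_2\delta_0\,e^{\omega(x_Q-T)_+}\qquad\text{for all }Q,
\end{equation}
with $C_2\lesssim1$ independent of $T$. By \eqref{crude} we may assume that \eqref{ind} also holds for $T=-1$ and $U=\cU(0)$; note that $\chi_{-1}=0$ on $\Omega$.

Suppose that $U^T=\cU(V^T)$, with $V^T=\chi_TU^T$, satisfies \eqref{ind} for some $T\ge-1$. We construct a solution of length $T+1$. Put
\[
\dist(V,V')=\sup_{y_0}\big\|e^{-\omega(x-T)-\theta|y-y_0|}(V-V')\big\|_{L^2(\Omega)} .
\]
Let $\mathcal K$ be the set of backgrounds that vanish for $x\ge T+2$ and satisfy $\dist(V,V^T)\le\delta$. This is a complete metric space. For $V,V'\in\mathcal K$,
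\[
L_V\big(\cU(V)-\cU(V')\big)=\big(A^k(V')-A^k(V)\big)\partial_k\cU(V'),
\]
with zero boundary data. By Lemma \ref{solve},
\begin{equation}\label{contr}
\dist\big(\cU(V),\cU(V')\big)\lesssim\dist(V,V')\sup_{x\le T+2}|\nabla\cU(V')| .
\end{equation}
Taking $V'=V^T$ gives $\dist(\cU(V),U^T)\lesssim\delta_0$. Together with \eqref{ind} and \eqref{em}, this yields
\[
\|\cU(V)\|_{H^4(Q)}\lesssim\delta_0e^{\omega(x_Q-T)_+}\qquad\text{for all }V\in\mathcal K .
\]
Also $\dist(\chi_{T+1}U^T,V^T)\lesssim\delta_0$. Since $\delta_0\ll\delta$, the map $V\mapsto\chi_{T+1}\cU(V)$ sends $\mathcal K$ into itself, and by \eqref{contr} it is a contraction. Its fixed point gives a solution of length $T+1$. This solution satisfies \eqref{ind} with $T+1$ in place of $T$ and the same $C_2$.

So solutions of every finite length exist. By \eqref{ind}, a subsequence converges in $C^1_{loc}$ to a solution $v$ of \eqref{sys} with $\|v\|_{H^4(Q)}\le C_2\delta_0$ for all $Q$. It is a solution of infinite length, and Proposition \ref{uniform} gives statement (ii).

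Let $\tilde v$ be a Lipschitz solution with $|\tilde v|+|\nabla\tilde v|\le\delta$. Then
\begin{equation}\label{diff}
L_v(\tilde v-v)+\cC(\tilde v-v)=0,\qquad\text{where}\quad\cC(\tilde v-v)=\big(A^k(\tilde v)-A^k(v)\big)\partial_k\tilde v
\end{equation}
and $|\cC|\le C\delta$. If the data agree, then $\tilde v=v$ by Lemma \ref{solve}. This proves (i).

\subsection{Stability and convergence}

To prove (iii), let $Z_0=\tilde v_0-v_0$ with $\tn{Z_0}<\infty$. The data $v_0+tZ_0$, $0\le t\le1$, satisfy \eqref{data}. Let $v^t$ be the corresponding solutions, and let $Z^t$ solve $\cL_{v^t}Z^t=0$ with data $Z_0$.

By \eqref{diff} and \eqref{crude}, the difference $W=v^{t+\tau}-v^t$ satisfies $\|W\|_{H^2(Q)}=O(\tau e^{\omega x_Q/4})$. Here and in the next sentence the constants may depend on $Z_0$. Moreover $|\cL_{v^t}W|\le C|W|(|W|+|\nabla W|)$, so Lemma \ref{solve} with $\kappa=\omega$ gives $W-\tau Z^t=O(\tau^2)$ in $L^2_{loc}$, uniformly in $t$. Hence $\tilde v-v$ is the limit in $L^2_{loc}$ of convex combinations of the $Z^t$. By Proposition \ref{uniform}, $\|Z^t(x,\cdot)\|_{L^1}\lesssim\tn{Z_0}$ for all $x$ and $t$. Fatou's lemma and continuity give (iii).

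To prove (iv), we restore $\eps$. Suppose first that the $v_0^\eps$ are supported in a fixed interval. By (ii) and Helly's theorem, every sequence $\eps\to0$ has a subsequence along which $v^\eps$ converges in $L^1_{loc}$, locally uniformly in $x$. The limit $v$ is Lipschitz in $x$ with values in $L^1$, takes the data $\bar v$, and has $\mathrm{TV}(v(x,\cdot))\le\Lambda\delta_0$. So it has values in $\mathcal D$ if $\delta_0$ is small.

By (ii), $\eps\nabla v^\eps\to0$ in $L^1_{loc}$. Hence $v$ solves \eqref{inv}. Multiplying \eqref{sys} by $v^\eps$ gives
\[
q^1(v^\eps)_x+q^2(v^\eps)_y=\eps\,\partial_k\big(v^\eps\cdot B^{kl}\partial_lv^\eps\big)-\eps\,\partial_kv^\eps\cdot B^{kl}\partial_lv^\eps .
\]
The last term is nonpositive, so $v$ satisfies \eqref{entropy}. By \cite{BG24}, $v$ is the entropy solution. Therefore the whole family converges.

For general data, let $\tilde v^\eps$ be the solution with data $\chi(|y|-R)v_0^\eps$, where $R\ge1\ge\eps$. These data satisfy \eqref{data} with $C\delta_0$ in place of $\delta_0$, which is allowed after decreasing $\delta_0$. Apply \eqref{crude} to \eqref{diff} in the rescaled variables. It shows that $v^\eps-\tilde v^\eps$ is exponentially small in $1/\eps$ on compact subsets of the triangle $\{\omega x+\theta|y|<\theta R\}$. On any given compact set, the entropy solutions with data $\bar v$ and $\chi(|y|-R)\bar v$ agree for large $R$. This proves (iv) and completes the proof of Theorem \ref{main}. \qed

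\end{document}
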